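\documentclass[10pt]{amsart}
\usepackage{amssymb}

\title{Banach spaces uniformly homeomorphic to $c_0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\triple}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\N}{\mathbb N}
\newcommand{\M}{\mathbb M}
\newcommand{\eps}{\epsilon}
\newcommand{\ga}{\gamma}
\DeclareMathOperator{\sgn}{sgn}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{probl}[thm]{Problem}

\begin{document}

\begin{abstract}
We show that $c_0$ is not determined by its uniform structure. A Banach space is uniformly homeomorphic to $c_0$ exactly when its dual is isomorphic to $\ell_1$ and its Szlenk index is summable, and such a space need not contain $c_0$.
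\end{abstract}

\maketitle

\section{Introduction}
A real Banach space is \emph{determined by its uniform structure} if every Banach space uniformly homeomorphic to it is linearly isomorphic to it. In the case of $c_0$, the main linear information known to survive a uniform homeomorphism is a numerical bound on derivations of the dual ball.

\begin{defi}
For a weak$^*$ compact set $K\subseteq X^*$ and $\eps>0$, let $\iota_\eps K$ be what remains of $K$ after removing all relatively weak$^*$ open subsets of diameter at most $\eps$. The space $X$ has \emph{summable Szlenk index} if, for some constant $M$,
$$
\iota_{\eps_1}\cdots\iota_{\eps_n}B_{X^*}\neq\emptyset\;\Rightarrow\;\eps_1+\cdots+\eps_n\leqslant M.
$$
\end{defi}

W. B. Johnson, J. Lindenstrauss and G. Schechtman \cite{JLS} proved that $\ell_p$ is determined by its uniform structure for $1<p<\infty$, and that a $C(K)$ space uniformly homeomorphic to $c_0$ is isomorphic to $c_0$. G. Godefroy, N. J. Kalton and G. Lancien showed that $c_0$ is determined by its Lipschitz structure \cite{GKL1}. They also showed that a space uniformly homeomorphic to $c_0$ has summable Szlenk index and dual isomorphic to $\ell_1$ \cite{GKL2}. Later, S. A. Argyros, I. Gasparis and P. Motakis \cite{AGM} constructed a space $\mathfrak X_0$ with these two properties that contains no copy of $c_0$. Whether $c_0$ is determined by its uniform structure has, to our knowledge, remained open (see the survey \cite{GLZ}). We settle the problem by showing that the necessary conditions of \cite{GKL2} are sufficient.

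\begin{thm}\label{main}
The following are equivalent for a Banach space $X$.
\begin{enumerate}
\item[(i)] $X$ is uniformly homeomorphic to $c_0$,
\item[(ii)] $X$ is coarsely equivalent to $c_0$,
\item[(iii)] $X^*$ is isomorphic to $\ell_1$ and $X$ has summable Szlenk index.
\end{enumerate}
\end{thm}

The new implication is (iii)$\Rightarrow$(i). Applied to $\mathfrak X_0$, it gives the following.

\begin{cor}
There is a Banach space that is uniformly homeomorphic to $c_0$ and has no subspace isomorphic to $c_0$.
\end{cor}

In Proposition \ref{sharp} we give a second counterexample $Y$, whose short proof depends neither on Theorem \ref{main} nor on \cite{AGM}. There the homeomorphism $Y\to c_0$ is Lipschitz, and its inverse can be given any modulus of continuity weaker than Lipschitz. So the hypothesis of the theorem in \cite{GKL1} cannot be relaxed.

Two recent results point in the same direction. B. Sari \cite{Sari} found a coarse Lipschitz embedding of $c_0$ into a separable dual, and \cite{OAI} constructs a separable space $Z$ without copies of $c_0$ that is Lipschitz equivalent to $Z\oplus c_0$. Neither statement gives an equivalence with $c_0$ itself.

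One step is adapted from C. Rosendal's work on separation ratios \cite{Ros}. He builds a coarse embedding from maps that are each controlled at two scales only, by dilating them, placing them in independent complemented subspaces of the target, and adding up. We use this scheme in the last step of Proposition \ref{sharp}. The proof of Theorem \ref{main} also involves a sum over scales, in subspaces that move with the point. The scale $2^j$ is assigned those coordinates at which the tail of the vector has norm about $2^j$ (Lemma \ref{section}), and the same tails drive the deformation in Lemma \ref{deform}.

Three further ideas are borrowed. Our model spaces are of Bourgain--Delbaen type \cite{BD} and, as in \cite{AGM}, are built from long averages. Obtaining homeomorphisms from nonlinear sections of quotient maps goes back to I. Aharoni and J. Lindenstrauss \cite{AL} and was developed for locally split quotients by Kalton \cite{Kal}. The last step is Pe\l czy\'nski's decomposition method.

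\section{Proofs}
We write $X\cong Y$ for linear isomorphism and $X\sim Y$ for uniform homeomorphism. A \emph{decomposition} of $X$ is a sequence of finite rank projections $0=P_0,P_1,\ldots$ with $P_mP_n=P_{\min(m,n)}$ and $P_mx\to x$ for all $x$. A \emph{blocking} is a subsequence starting with $P_0$. For an interval of integers $E=(a,b]$, put $P_E=P_b-P_a$. After renorming, we may assume that the decomposition is \emph{bimonotone}, that is, $\norm{P_E}\leqslant1$ for all $E$. Then also $\norm{I-P_m}\leqslant 1$.

\begin{defi}
A decomposition is \emph{asymptotic $c_0$}, with constant $C$, if
\begin{equation}\label{asym}
\norm{x_1+\cdots+x_l}\leqslant C\max_i\norm{x_i}
\end{equation}
whenever $x_i\in P_{E_i}X$ for intervals $E_1<\cdots<E_l$ with $l\leqslant\min E_1$.
\end{defi}

This property passes to blockings, and it suffices to check it for adjacent intervals. The next lemma is essentially due to H. Knaust, E. Odell and T. Schlumprecht \cite{KOS}.

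\begin{lemma}\label{szlenk}
If $X^*\cong\ell_1$ and $X$ has summable Szlenk index, then $X$ has an asymptotic $c_0$ decomposition.
\end{lemma}

\begin{proof}
Since $X^*$ has a basis, $X$ has a shrinking basis \cite{JRZ}. We take it to be bimonotone, with projections $P_m$, and let $M$ be the summability constant.

Fix $l$. For $m_0<\cdots<m_l$, choose $f=f_{m_0\ldots m_l}\in B_{X^*}$ maximising the sum $\sum_{i=1}^l\norm{fP_{(m_{i-1},m_i]}}$. By Ramsey's theorem, every infinite subset of $\N$ has an infinite subset $\M$ for which there are $\alpha_i\geqslant0$ with
$$
\alpha_i\leqslant\norm{f_{m_0\ldots m_l}P_{(m_{i-1},m_i]}}\leqslant\alpha_i+1/l
$$
for all tuples from $\M$. For $i=l,\ldots,0$, let $f_{m_0\ldots m_{i-1}}$ be the weak$^*$ limit of $f_{m_0\ldots m_i}$ as $m_i$ runs along a free ultrafilter on $\M$. For $-1\leqslant i\leqslant l$, let $K_i$ be the set of all $f_{m_0\ldots m_i}$. As the projections have finite rank, $\norm{f_{m_0\ldots m_i}P_{(m_{i-1},m_i]}}\geqslant\alpha_i$ for $i\geqslant 1$.

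Suppose that $i\geqslant1$ and that $K\supseteq K_i$ is weak$^*$ compact. Then $K_{i-2}\subseteq K$. If $\alpha_i>0$, we even have $K_{i-2}\subseteq\iota_{\alpha_i/2}K$. Indeed, the basis is shrinking, so any weak$^*$ neighbourhood of $f=f_{m_0\ldots m_{i-2}}$ contains some $g=f_{m_0\ldots m_i}$ with $\norm{f-fP_{m_{i-1}}}<\alpha_i/2$, and then $\norm{g-f}>\alpha_i/2$.

Descending in steps of two from $i=l$ and from $i=l-1$, we get $\sum\alpha_i\leqslant4M$. Thus \eqref{asym} holds with $C=4M+1$ for any $l$ intervals $(m_{i-1},m_i]$ with $m_i\in\M$. Choose such sets $\M_1\supseteq\M_2\supseteq\cdots$ for $l=1,2,\ldots$ and an increasing sequence $m_j\in\M_{j+1}$, $j\geqslant 1$. The blocking $(P_{m_j})$ is as required.
\end{proof}

We now introduce the model spaces.

\begin{defi}\label{system}
Let $\Theta\geqslant1$ and $\eps_s=(16\Theta)^{-s}$. Let $\Gamma$ be an infinite set whose elements carry integers $1\leqslant s(\ga)\leqslant r(\ga)$, with each set $\{r\leqslant m\}$ finite, and put $\Sigma_m=\{s\leqslant m<r\}$. A real matrix $A=(a_{\ga\xi})_{\ga,\xi\in\Gamma}$ is \emph{$\Theta$-diffuse} if, for all $\ga$, $\xi$ and $m$,
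\begin{enumerate}
\item[(a)] $a_{\ga\xi}=0$ unless $s(\ga)<r(\ga)$ and $[s(\xi),r(\xi)]\subseteq[s(\ga),r(\ga)]$,
\item[(b)] $\sum_{\xi}|a_{\ga\xi}|\leqslant\Theta$,
\item[(c)] $\sum_{\xi\in\Sigma_m}|a_{\ga\xi}|\leqslant\eps_{s(\ga)}$.
\end{enumerate}
For $x\in\ell_\infty(\Gamma)$, put $t_m(x)=\sup\{|x(\ga)|: s(\ga)\geqslant m\}$, with $\sup\emptyset=0$. Define the closed subspaces
$$
Z=\{x\in\ell_\infty(\Gamma): t_m(x)\to0\},\qquad W_A=\{x\in Z: x-Ax\in c_0(\Gamma)\}.
$$
\end{defi}

\begin{proof}[Proof of Theorem \ref{main}]
A uniform homeomorphism between Banach spaces is a coarse equivalence, so (i) implies (ii). That (ii) implies (iii) is known. Coarse equivalences of Banach spaces preserve separability, infinite dimension, the class of $\mathcal L_\infty$ spaces (see \cite{JMS}) and summability of the Szlenk index (\cite{GKL2}; see \cite{CFL} for the coarse case). So $X$ is an infinite-dimensional $\mathcal L_\infty$ space with separable dual, whence $X^*\cong\ell_1$ \cite{LS}.

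Now assume (iii). By Lemma \ref{szlenk}, $X$ has an asymptotic $c_0$ decomposition $(P_m)$, which we take to be bimonotone with $P_m\neq P_{m-1}$. We shall use Lemmas \ref{deform}--\ref{section} below.

We first show that $X\oplus c_0\sim c_0$. By Lemmas \ref{model} and \ref{embed}, we may view $X$ as a subspace of some $W=W_A$, invariant under an asymptotic $c_0$ decomposition of $W$. Let $q\colon W\to V=W/X$ be the quotient map. Since $X^{**}\cong\ell_\infty$ is injective, the inclusion $X\to X^{**}$ extends to an operator $J\colon W\to X^{**}\subseteq W^{**}$. Then $L(qw)=w-Jw$ defines an operator $L\colon V\to W^{**}$ with $q^{**}Lv=v$. Lemmas \ref{deform} and \ref{section} give $c_0\sim W\sim X\oplus V$. A uniform homeomorphism may be assumed to fix $0$, and it then acts coordinatewise on $c_0$-sums. Hence
$$
c_0\cong c_0(c_0)\sim c_0(X\oplus V)\cong X\oplus c_0(X\oplus V)\sim X\oplus c_0.
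$$

It remains to show that $X\sim X\oplus c_0$. Pick norm one functionals $f_m=f_mP_{\{m\}}$, and note that they are $1$-separated. When $X^*$ is identified with $\ell_1$, a subsequence converges coordinatewise. Take differences of disjoint consecutive pairs from it and apply the Bessaga--Pe\l czy\'nski selection principle. This gives functionals $g_n=g_nP_{E_n}$, with $E_1<E_2<\cdots$, that are equivalent to the unit vector basis of $\ell_1$ and span a complemented subspace of $X^*$.

Define $q\colon X\to c_0$ by $qx=(g_n(x))_n$. Then $q^*$ has a left inverse $Q$, so $q$ is onto and $L=Q^*|_{c_0}$ satisfies $q^{**}Lv=v$. The kernel of $q$ is invariant under the blocking $(P_{\max E_n})$. By Lemma \ref{section},
$$
X\sim\ker q\oplus c_0\cong\ker q\oplus c_0\oplus c_0\sim X\oplus c_0,
$$
which completes the proof.
\end{proof}

\begin{lemma}\label{deform}
If $A$ is $\Theta$-diffuse, then $W_A\sim c_0$.
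\end{lemma}

\begin{proof}
Since $W_0=c_0(\Gamma)$, it suffices to show that $W_{\theta A}\sim W_{\theta'A}$ whenever $\theta,\theta'\in[0,1]$ and $\kappa=\theta'-\theta$ satisfies $|\kappa|\leqslant 1/(12\Theta)$.

Let $\sigma(c,t)=\sgn(c)(|c|-t)_+$, which is $1$-Lipschitz in each of $c\in\mathbb R$ and $t\geqslant 0$. For $x\in Z$, put
$$
\tau_m(x)=\max\{t_m(x),\,2\norm x-2^{m+1}\},\qquad
N(x)(\ga)=\sigma\big(Ax(\ga),\,\Theta\tau_{r(\ga)}(x)\big).
$$
Since $\tau_m(x)\to0$, we have $N(x)-Ax\in c_0(\Gamma)$. Since $|Ax(\ga)|\leqslant\Theta t_{s(\ga)}(x)$, we also have $|N(x)|\leqslant\Theta\,\partial x$ pointwise, where
$$
\partial x(\ga)=t_{s(\ga)}(x)-t_{r(\ga)}(x)=\sum_m\big(t_m(x)-t_{m+1}(x)\big)1_{\Sigma_m}(\ga).
$$
Write $|A|=(|a_{\ga\xi}|)$. Conditions (a) and (c) give $(|A|1_{\Sigma_m})(\ga)\leqslant\eps_{s(\ga)}1_{\Sigma_m}(\ga)$, so
\begin{equation}\label{osc}
(|A|\,\partial x)(\ga)\leqslant\eps_{s(\ga)}\,\partial x(\ga).
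\end{equation}
Therefore the series $R(x)=\sum_{j\geqslant0}(\theta'A)^jN(x)$ converges and $|R(x)|\leqslant2\Theta\,\partial x$. In particular, $R(x)\in Z$ and $\norm{\kappa R(x)}\leqslant\norm x/6$.

Define $\Phi\colon Z\to Z$ by $\Phi(x)=x+\kappa R(x)$. Then
$$
(I-\theta'A)\Phi(x)=(I-\theta A)x+\kappa\big(N(x)-Ax\big),
$$
so $x\in W_{\theta A}$ if and only if $\Phi(x)\in W_{\theta'A}$. It is thus enough to prove that $\Phi$ is a uniform homeomorphism of $Z$.

Consider the subsets $S_1=\{\norm x\leqslant2\}$ and $S_M=\{2^{M-2}\leqslant\norm x\leqslant2^M\}$, $M\geqslant2$, of $Z$. A set whose norms lie in an interval $[\rho/2,\rho]$ is contained in one of them. Fix $M,i\geqslant1$ and put
$$
w_s=(4\Theta)^{\min\{(s-M)_+,\,i\}},\qquad\triple h=\sup_\ga w_{s(\ga)}|h(\ga)|.
$$
Then $\norm h\leqslant\triple h\leqslant(4\Theta)^i\norm h$ and $w_mt_m(h)\leqslant\triple h$. We claim that
\begin{equation}\label{contr}
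\triple{\kappa R(x)-\kappa R(y)}\leqslant\tfrac12\triple{x-y}+4^{-i}\qquad\text{for }x,y\in S_M.
\end{equation}

Put $h=x-y$, $n=N(x)-N(y)$ and $k=R(x)-R(y)$, so that $k=n+\theta'Ak$. We always have $|n(\ga)|\leqslant3\Theta\norm h$. If $s(\ga)>M$, then $\tau_{r(\ga)}=t_{r(\ga)}$ on $S_M$, and so $|n(\ga)|\leqslant2\Theta t_{s(\ga)}(h)$. Hence $\triple n\leqslant3\Theta\triple h$.

Next, $k(\xi)=0$ if $s(\xi)=r(\xi)$. Also $k(\xi)=0$ if $r(\xi)\leqslant M-3$. Indeed, $\tau_m(x)\geqslant\norm x$ for $1\leqslant m\leqslant M-3$, so $N(x)$ vanishes on $\{r\leqslant M-3\}$. By (a), so does $R(x)$, and likewise $R(y)$.

We now estimate $w_s|Ak(\ga)|$, where $s=s(\ga)$. If $s\geqslant M+i$, then \eqref{osc} gives
$$
w_s|Ak(\ga)|\leqslant(4\Theta)^i\cdot\eps_{M+i}\cdot2\Theta\cdot2^{M+1}\leqslant\tfrac12\,4^{-i}.
$$
If $s<M+i$, let $p=\max\{s,M\}$, so that $w_{p+1}=4\Theta w_s$. By (b), the $\xi$ with $s(\xi)>p$ contribute at most $\frac14\triple k$. Any other $\xi$ with $a_{\ga\xi}k(\xi)\neq0$ satisfies
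$$
s\leqslant s(\xi)\leqslant p,\qquad s(\xi)<r(\xi),\qquad r(\xi)\geqslant p-2,
$$
and therefore lies in $\Sigma_{p-3}\cup\cdots\cup\Sigma_p$. By (c), these $\xi$ contribute at most $4\eps_s\triple k\leqslant\frac14\triple k$. Altogether,
$$
\triple k\leqslant3\Theta\triple h+\tfrac12\triple k+\tfrac12\,4^{-i},
$$
and \eqref{contr} follows.

If $x,y\in Z$ lie in no common $S_M$, then one of their norms is at most half the other. In that case $\norm{\kappa R(x)-\kappa R(y)}\leqslant\frac16(\norm x+\norm y)\leqslant\frac12\norm{x-y}$. Together with \eqref{contr}, this shows that, for all $x,y\in Z$ and $i\geqslant1$,
\begin{align*}
\norm{\Phi(x)-\Phi(y)}&\leqslant2(4\Theta)^i\norm{x-y}+2\cdot4^{-i},\\
\norm{x-y}&\leqslant2(4\Theta)^i\norm{\Phi(x)-\Phi(y)}+2\cdot4^{-i}.
\end{align*}
So $\Phi$ is a uniform homeomorphism onto its image.

Finally, given $z\in Z$, put $x_0=z$ and $x_{j+1}=z-\kappa R(x_j)$. By induction, $\norm{x_j-z}\leqslant\norm z/5$, so all the $x_j$ lie in a single $S_M$. Iterating \eqref{contr}, we get
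$$
\norm{x_{j+l}-x_j}\leqslant2^{-j}(4\Theta)^i\norm z+2\cdot4^{-i}
$$
for all $i,j,l$. Thus $(x_j)$ is Cauchy, and its limit $x$ satisfies $\Phi(x)=z$.
\end{proof}

For $x\in\ell_\infty(\Gamma)$, condition (c) and the contraction principle give a unique $y\in\ell_\infty(\Gamma)$ with
\begin{equation}\label{proj}
y=x\text{ on }\{r\leqslant m\},\qquad y=Ay\text{ on }\Sigma_m,\qquad y=0\text{ on }\{s>m\}.
\end{equation}
We denote it by $P^A_mx$.

\begin{lemma}\label{model}
The operators $P_m^A$ form an asymptotic $c_0$ decomposition of $W_A$.
\end{lemma}

\begin{proof}
Write $P_m=P^A_m$. These operators have finite rank and norm at most $2\Theta$, and uniqueness in \eqref{proj} gives $P_mP_n=P_{\min(m,n)}$. By (a),
$$
(I-A)P_mx=1_{\{r\leqslant m\}}(I-A)x,
$$
so $P_mx\in W_A$. The vector $z=x-P_mx$ vanishes on $\{r\leqslant m\}$, equals $x$ on $\{s>m\}$ and equals $(x-Ax)+Az$ on $\Sigma_m$. By (b) and (c),
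\begin{equation}\label{tail}
\norm{x-P_mx}\leqslant2\sup_{r(\ga)>m}|(x-Ax)(\ga)|+2\Theta t_{m+1}(x).
\end{equation}
For $x\in W_A$, this tends to $0$.

Now let $x=x_1+\cdots+x_l$, where $x_i\in P_{(m_{i-1},m_i]}W_A$, $\norm{x_i}\leqslant1$ and $l\leqslant m_0+1$. The vectors $x_i-Ax_i$ are disjointly supported, so $\norm{x-Ax}\leqslant2\Theta$. Moreover, $x_i$ vanishes on $\{r\leqslant m_{i-1}\}$ and on $\{s>m_i\}$, so $|x|\leqslant1$ outside $\Sigma_{m_1}\cup\cdots\cup\Sigma_{m_l}$. If $s(\ga)>m_0$, then $l\eps_{s(\ga)}\leqslant\frac12$, and hence
$$
|x(\ga)|\leqslant2\Theta+|Ax(\ga)|\leqslant3\Theta+\tfrac12t_{m_0+1}(x).
$$
Thus $t_{m_0+1}(x)\leqslant6\Theta$. Since $P_{m_0}x=0$, \eqref{tail} gives $\norm x\leqslant16\Theta^2$.
\end{proof}

\begin{lemma}\label{embed}
Suppose $X$ is infinite-dimensional and has an asymptotic $c_0$ decomposition. Then, for some $\Theta$ and some $\Theta$-diffuse $A$, the space $X$ is isomorphic to a subspace of $W_A$ invariant under all $P_m^A$.
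\end{lemma}

\begin{proof}
Let the decomposition be bimonotone with constant $C_0$. Put $C=C_0+1$, $\Theta=2C$ and $n_s=\lceil4C/\eps_s\rceil+1$. Pass to a blocking with non-zero blocks in which, for $s\geqslant2$, the $s$th block begins after the old index $n_s$. Then \eqref{asym} holds with constant $C$ for any $l\leqslant n_s$ successive intervals in $[s,\infty)$; for $s=1$, split off the first block. By duality, for such intervals and all $f\in X^*$,
\begin{equation}\label{dual}
\sum_{i=1}^l\norm{fP_{E_i}}\leqslant C\norm f.
\end{equation}

For each non-empty finite interval $E$, let $\mathcal F_E$ be a finite $\frac12$-net in the unit sphere of $\{f\in X^*: f=fP_E\}$. Every $g=gP_E$ is then a linear combination of members of $\mathcal F_E$ whose coefficients have absolute sum at most $2\norm g$. Let $\Gamma$ be the set of pairs $\ga=(E,f)$ with $f\in\mathcal F_E$, and put $[s(\ga),r(\ga)]=E$.

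If $E$ is a singleton, the row of $A$ at $\ga=(E,f)$ is zero. Otherwise let $s=\min E$. Going from left to right, cut off minimal subintervals $E'$ of $E$ with $\norm{fP_{E'}}>\eps_s/2$ for as long as possible. By \eqref{dual}, there are fewer than $2C/\eps_s$ of them. Separate the last point from each. Together with the remainder, this partitions $E$ into at most $n_s$ intervals $E_i$, each of which is a singleton or satisfies $\norm{fP_{E_i}}\leqslant\eps_s/2$. Expanding each $fP_{E_i}$ over $\mathcal F_{E_i}$, we obtain
$$
f=\sum_i\sum_{g\in\mathcal F_{E_i}}a_{\ga,(E_i,g)}\,g,
$$
and we set the other entries of the row equal to $0$. Condition (a) is clear and (b) follows from \eqref{dual}. Condition (c) holds because at most one $E_i$ contains both $m$ and $m+1$, and that $E_i$ is not a singleton.

Define $Ux(E,f)=f(x)$. Then $\frac12\norm x\leqslant\norm{Ux}\leqslant\norm x$ and $t_m(Ux)\leqslant\norm{x-P_{m-1}x}$. Also, $Ux-AUx$ vanishes on $\{s<r\}$ and equals $Ux$ on $\{s=r\}$. So $Ux\in W_A$. Finally, $UP_mx=P^A_mUx$ by uniqueness in \eqref{proj}.
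\end{proof}

\begin{lemma}\label{section}
Let $W$ have an asymptotic $c_0$ decomposition $(P_m)$, and let $q\colon W\to V$ be a surjective operator whose kernel is invariant under all $P_m$. Suppose there is an operator $L\colon V\to W^{**}$ with $q^{**}Lv=v$ for all $v\in V$. Then $W\sim\ker q\oplus V$.
\end{lemma}

\begin{proof}
It suffices to find a uniformly continuous $S\colon V\to W$ with $qS(v)=v$. For then $(z,v)\mapsto z+S(v)$ has the uniformly continuous inverse $w\mapsto(w-S(qw),qw)$.

Assume that $(P_m)$ is bimonotone with constant $C$ and that $V$ carries the quotient norm. The $P_m$ induce a bimonotone decomposition of $V$, which we denote in the same way. A finite sum $\Lambda=\sum\beta_mP_{\{m\}}$ acts on $W$, on $V$, and from $W^{**}$ to $W$. Its norm on $W$ bounds the other two, and $q\Lambda L=\Lambda$ on $V$.

For $v\in V$, put $\rho=1+\norm v$ and
$$
\tau_m=\max\big\{\norm{v-P_{m-1}v},\ \min\{\rho,\rho^2/m\}\big\}.
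$$
This sequence is positive and non-increasing, tends to $0$, and equals $\rho$ for $m\leqslant\rho$. Each $\tau_m$ is a $2$-Lipschitz function of $v$.

For $j\in\mathbb Z$, let $\psi_j(t)=\cos\big(\frac\pi2(\log_2t-j)\big)$ on $[2^{j-1},2^{j+1}]$ and $\psi_j(t)=0$ elsewhere. Then $\psi_j$ has Lipschitz constant at most $5\cdot2^{-j}$, and $\sum_j\psi_j(t)^2=1$ for $t>0$. Put
$$
\Lambda_j=\sum_m\psi_j(\tau_m)P_{\{m\}},\qquad E_j=\{m: 2^{j-2}<\tau_m<2^{j+2}\}.
$$
Each $E_j$ is a finite interval, empty when $2^j\geqslant4\rho$. The sequence $(\psi_j(\tau_m))_m$ is unimodal, so $\Lambda_j$ is an average of interval projections. Hence $\norm{\Lambda_j}\leqslant1$ and $\norm{\Lambda_jv}\leqslant\norm{P_{E_j}v}\leqslant2^{j+2}$. We may therefore define
$$
S(v)=\sum_{j\in\mathbb Z}\Lambda_jL\Lambda_jv,
$$
and $qS(v)=\sum_j\Lambda_j^2v=v$.

Suppose that $\norm{v-v'}\leqslant\delta\leqslant1$, and mark the objects associated with $v'$ by primes. Put $\lambda=1+C\lceil\log_2(1+1/\delta)\rceil$. We shall twice use the following fact.
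\begin{enumerate}
\item[$(*)$] Let $x_i\in W$ be supported on at most $1+\rho/\delta$ disjoint finite intervals, at most one of which meets $[1,\rho]$. Then $\norm{\sum x_i}\leqslant\lambda\max\norm{x_i}$.
\end{enumerate}
To see this, set the first interval aside. Collect the others into consecutive groups of sizes $p,2p,4p,\ldots$, where $p=\lfloor\rho\rfloor+1$, and apply \eqref{asym} to each group.

The terms with $2^j\leqslant16\delta$ contribute at most $128\delta\norm L$ to each of $S(v)$ and $S(v')$. So fix $j$ with $2^j>16\delta$. Since $|\tau_m-\tau_m'|\leqslant2\delta$, both $\Lambda_j$ and $\Lambda'_j$ are supported on $E_j$. Split $E_j$ into the intervals
$$
\{m\in E_j:\rho-i\delta<\tau_m\leqslant\rho-(i-1)\delta\},\qquad1\leqslant i\leqslant\lceil\rho/\delta\rceil.
$$
On each of them, the monotone sequences $(\tau_m)$ and $(\tau'_m)$ vary by at most $\delta$ and $5\delta$ respectively. So there $\psi_j(\tau_m)-\psi_j(\tau_m')$ is bounded by $10\delta2^{-j}$ and has total variation at most $30\delta2^{-j}$. Summation by parts on each interval, followed by $(*)$, gives $\norm{\Lambda_j-\Lambda_j'}\leqslant40\lambda\delta2^{-j}$. The difference of the $j$th terms of $S(v)$ and $S(v')$ equals
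$$
(\Lambda_j-\Lambda'_j)L\Lambda_jv+\Lambda_j'L(\Lambda_j-\Lambda_j')P_{E_j}v+\Lambda_j'L\Lambda_j'(v-v').
$$
It is thus supported on $E_j$ and has norm at most $321\lambda\delta\norm L$.

There are at most $\rho/\delta$ integers $j$ with $16\delta<2^j<4\rho$. Within a residue class modulo $4$, the $E_j$ are disjoint and at most one of them meets $[1,\rho]$. Applying $(*)$ to each class, we obtain
$$
\norm{S(v)-S(v')}\leqslant(256+1284\lambda^2)\,\delta\,\norm L.
$$
This bound is independent of $v$ and tends to $0$ with $\delta$.
\end{proof}

\section{Examples}
Lemmas \ref{deform} and \ref{embed} alone already show that $c_0$ is not determined by its uniform structure.

\begin{exa}
The unit vector basis of Tsirelson's reflexive space $T^*$ \cite{Tsi} satisfies \eqref{asym} with $C=2$. So $T^*$ embeds linearly into a space uniformly homeomorphic to $c_0$, whereas $c_0$ has no infinite-dimensional reflexive subspace.
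\end{exa}

The second example shows how close to bi-Lipschitz the homeomorphism can be.

\begin{prop}\label{sharp}
There is a Banach space $Y$, not isomorphic to a subspace of $c_0$, with the following property. Whenever $\omega(t)\geqslant t$ for all $t\geqslant0$ and $\lim_{t\to0_+}\omega(t)/t=\infty$, there is a bijection $\phi\colon Y\to c_0$ such that, for all $x,y\in Y$,
$$
\tfrac13\norm{\phi(x)-\phi(y)}\leqslant\norm{x-y}\leqslant124\,\omega\big(\norm{\phi(x)-\phi(y)}\big).
$$
\end{prop}

\begin{proof}
A node of level $0$ is an integer $m\geqslant2$, with $s(m)=r(m)=m$. A node of level $j+1$ is a tuple $\ga=(\xi_1,\ldots,\xi_n,m)$, where the $\xi_i$ are nodes of level $j$, $m$ is an integer and
$$
n=s(\xi_1),\qquad r(\xi_i)<s(\xi_{i+1}),\qquad r(\xi_n)<m.
$$
For such a node, put $s(\ga)=n$, $r(\ga)=m$ and $Ax(\ga)=\frac1n\sum_ix(\xi_i)$. On level $0$, put $Ax=0$.

Let $\Gamma_k$ be the set of nodes of level less than $k$. It has finitely many nodes with any given value of $r$. On $\ell_\infty(\Gamma_k)$, the operator $G=(I-A)^{-1}=\sum_{j<k}A^j$ is positive and has norm at most $k$. Let $Y_k=G\,c_0(\Gamma_k)$, with the supremum norm, and $Y=\big(\sum_kY_k\big)_{c_0}$. With $t_m$ as in Definition \ref{system}, we have $t_m(Ga)\leqslant kt_m(a)$, so $t_m(x)\to0$ for $x\in Y_k$.

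\smallskip
\emph{Linear embeddings.} Suppose that $U\colon Y_k\to c_0$ is linear, $\norm{Ux}\geqslant\norm x$ for all $x$, and $\norm U<D$. The vectors $d_\ga=Ge_\ga$ have norm $1$, since the $A^je_\ga$ live on different levels. Every sequence of distinct $d_\ga$ is weakly null. So, for $v\in c_0$ with $\norm v<D$, we have $\norm{v+Ud_\ga}<D$ for all but finitely many $\ga$.

Put $z_\ga=d_\ga$ on level $0$ and $z_\ga=d_\ga+\sum_iz_{\xi_i}$ on higher levels. These vectors are non-negative and $(I-A)z_\ga\geqslant e_\ga$. By induction, $z_\ga(\ga)\geqslant j+1$ when $\ga$ has level $j$.

We claim that, whenever $\norm v<D$ and $j<k$, there are nodes $\ga$ of level $j$ with $s(\ga)$ arbitrarily large and $\norm{v+Uz_\ga}<D$. For $j=0$ this was just noted. For the inductive step, choose $\xi_1,\ldots,\xi_n$ in turn, keeping $\norm{v+Uz_{\xi_1}+\cdots+Uz_{\xi_i}}<D$, and then choose $r(\ga)$ large. Taking $v=0$ and $j=k-1$ gives $D>k$. Hence $Y$ does not embed linearly into $c_0$.

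\smallskip
\emph{The basic maps.} For $x\in Y_k$, put $\tau_m(x)=\max\{t_m(x),\norm x-m\}$ and
$$
H(x)(\ga)=g\big(Ax(\ga),\tau_{r(\ga)}(x)\big),\quad\text{where}\quad g(c,t)=\sgn(c)\min\{(|c|-1)_+,\,2t\}.
$$
Then $H\colon Y_k\to c_0(\Gamma_k)$ is $3$-Lipschitz and $H(0)=0$. For $0\leqslant\eta\leqslant\frac1{60}$, the map $F_\eta=I-A+\eta H$ is therefore also $3$-Lipschitz. We claim that
\begin{equation}\label{green}
G1_{B(x)}\leqslant5,\quad\text{where}\quad B(x)=\{\ga:|Ax(\ga)|>1+2\tau_{r(\ga)}(x)\}.
\end{equation}

Let $M=(1+\norm x)/2$. Every $\ga\in B(x)$ has $r(\ga)>M$. The set $\Sigma=\{s\leqslant M<r\}$ satisfies $A1_\Sigma\leqslant\frac121_\Sigma$, so $G1_\Sigma\leqslant2$. To treat $B'=B(x)\setminus\Sigma\subseteq\{s>M\}$, put
$$
p(\ga)=\log_2\frac{1+\tau_{s(\ga)}(x)}{1+\tau_{r(\ga)}(x)}.
$$
As $|Ax(\ga)|\leqslant\tau_{s(\ga)}(x)\leqslant\norm x$, we have $1_{B'}\leqslant p\leqslant\log_2(2M)$. By telescoping, $Ap(\ga)\leqslant p(\ga)/s(\ga)\leqslant p(\ga)/2$. So, if $s(\ga)>M$, then
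$$
G1_{B'}(\ga)\leqslant1+2Ap(\ga)\leqslant1+\frac{2\log_2(2s(\ga))}{s(\ga)}\leqslant3.
$$
At all other nodes, $G1_{B'}=AG1_{B'}$, and induction on the level gives the same bound. This proves \eqref{green}.

Now let $h=x-y$, $u=\norm{F_\eta(x)-F_\eta(y)}$ and $B=B(x)\cup B(y)$. The function $c-\eta g(c,t)$ is $1$-Lipschitz in $c$ and $2\eta$-Lipschitz in $t$. Off $B$, for both $x$ and $y$, it reduces to $c-\eta\sgn(c)(|c|-1)_+$, which is $1$-Lipschitz and within $\eta$ of $(1-\eta)c$. Hence, pointwise,
\begin{align*}
|h|&\leqslant u+A|h|+2\eta\norm h1_B,\\
|h|&\leqslant u+2\eta+(1-\eta)A|h|+3\eta\norm h1_B.
\end{align*}
Solve the first inequality by applying $G$. Solve the second, for $\eta=\frac1{60}$, by applying the positive operator $\sum_j(1-\eta)^jA^j$, which is dominated by $G$ and has norm at most $60$. Since $G1_B\leqslant10$, we obtain
\begin{equation}\label{two}
\norm h\leqslant2ku\quad\big(0\leqslant\eta\leqslant\tfrac1{60}\big),\qquad\norm h\leqslant120u+4\quad\big(\eta=\tfrac1{60}\big).
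\end{equation}

The map $F_0$ is onto $c_0(\Gamma_k)$. Suppose that $F_\eta$ is onto and $|\eta'-\eta|<1/(6k)$. For each $a\in c_0(\Gamma_k)$, the map $x\mapsto F_\eta^{-1}\big(a-(\eta'-\eta)H(x)\big)$ is then a contraction of $Y_k$, so $F_{\eta'}$ is onto. It follows that $\Psi_k=F_{1/60}$ is a bijection.

\smallskip
\emph{Dilating and summing.} Choose positive $\delta_k\to0$ so that $\omega(t)\geqslant kt$ for $t\leqslant\delta_k$, and define
$$
\phi\big((x_k)_k\big)=\big(\delta_k\Psi_k(x_k/\delta_k)\big)_k\in\Big(\sum_kc_0(\Gamma_k)\Big)_{c_0}=c_0.
$$
This map is $3$-Lipschitz. It is onto, since \eqref{two} gives $\norm{\delta_k\Psi_k^{-1}(a/\delta_k)}\leqslant120\norm a+4\delta_k$. Finally, with $t=\norm{\phi(x)-\phi(y)}$, \eqref{two} yields
$$
\norm{x-y}\leqslant\sup_k\,\min\{2kt,\ 120t+4\delta_k\}\leqslant124\,\omega(t),
$$
as required.
\end{proof}

The space $Y$ contains $c_0$, while the homeomorphisms given by Theorem \ref{main} are not known to be Lipschitz. This suggests the first of two questions.

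\begin{probl}
Does every space uniformly homeomorphic to $c_0$ admit a Lipschitz bijection onto $c_0$ with uniformly continuous inverse?
\end{probl}

\begin{probl}
How many isomorphism classes of Banach spaces are uniformly homeomorphic to $c_0$?
\end{probl}

\end{document}
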